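\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[breaklinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Strong asymptotics and a nonlinear Riemann-Hilbert problem for $L^p$ extremal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the monic polynomials of least weighted $L^p$ norm for $1\le p<\infty$. When $p=2$ these are orthogonal polynomials and their asymptotics are known throughout the complex plane. For other $p$, asymptotics on the support have been available for smooth perturbations of the Chebyshev weight, but not in general for the Legendre, Laguerre or Hermite weights. We obtain asymptotics in the whole plane, with error terms, for weights $\omega e^{-nV}$ in which $V$ is a one-cut analytic potential and $\omega$ has finitely many algebraic singularities. The equilibrium density may vanish to any order. At each edge, algebraic singularity or zero of the density, the rescaled polynomials converge to a universal entire function, characterised as the unique solution of a nonlinear Riemann-Hilbert problem. At regular edges the limits are $L^p$ analogues of the Airy and Bessel functions, and we express them through conformal maps onto explicit domains.
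\end{abstract}

\tableofcontents

\section{Introduction}
Let $1\le p<\infty$, let $\Sigma\subset\R$ be a closed interval and let $w:=\omega e^{-nV}$ be a weight on $\Sigma$. The {\em $L^p$ extremal polynomial} $P_n$ is the real monic polynomial of degree $n$ which attains
\begin{equation}
E_n:=\min_{P(x)=x^n+\cdots}\Big(\int_\Sigma |P(x)w(x)|^p\,dx\Big)^{1/p}.
\end{equation}
We refer to $V$ as the {\em potential}. The choice $V=0$ on a bounded interval gives a fixed weight. The polynomial $P_n$ is characterised by the relations
\begin{equation}\label{ortho}
\int_\Sigma x^k\,|P_n(x)|^{p-1}\sgn P_n(x)\,w(x)^p\,dx=0,\qquad k=0,\ldots,n-1 .
\end{equation}
For $p=2$ these are linear. For other $p$ they are not, and the three-term recurrence, the Christoffel-Darboux formula and the matrix Riemann-Hilbert (RH) problem are all lost.

In this paper we find the large $n$ behaviour of $P_n$ at every point of the plane when the equilibrium measure of $V$ is supported on one interval. We do not treat supports with several components, the birth of a cut, or potentials which depend on $n$.

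\subsection{Motivations}
We first recall what is known about $P_n$ and then describe where our techniques come from.

The asymptotics of $E_n$ for fixed weights go back to Bernstein \cite{Bernstein}. Mhaskar and Saff \cite{MS} found the $n$-th root behaviour of $E_n$ for the Freud weights $e^{-|x|^a}$. Strong asymptotics {\em off} the support were obtained by Lubinsky and Saff \cite{LS87,LS88}. The theory for varying and exponential weights was developed further in \cite{Totik,LL}, where one also finds asymptotics in the mean on the support. Recent work on norms and exterior asymptotics for general sets includes \cite{BEZ,AZ}.

Pointwise asymptotics {\em on} the support, where the zeros lie, have proved much harder. Kro\'o and Peherstorfer \cite{KP07} single this out as the main open question of the subject. They answer it for $1<p<\infty$ when $w^p$ is $(1-x^2)^{-1/2}$ times a smooth positive function, and they treat $p=1,\infty$ in \cite{KP08}. These weights are special, because the extremal polynomial is then close to a single cosine right up to the endpoints. To our knowledge the question has remained open for general $p$ already when $w=1$ on $[-1,1]$, and for exponential weights. In particular, no analogue of the Mehler-Heine or Plancherel-Rotach formulae has been known. For even $p$ the question also has a numerical meaning, since the zeros of $P_n$ are the nodes of Gauss-Tur\'an quadrature \cite{Turan}. For unweighted Chebyshev polynomials, that is $p=\infty$, scaling limits at a hard edge were recently found in \cite{BE}.

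For $p=2$, by contrast, the steepest descent method gives a complete picture. It covers analytic potentials \cite{DKMVZ}, Freud weights \cite{KM}, Jacobi-type weights \cite{KMVV,Vanlessen} and singular points, where Painlev\'e equations appear \cite{BI,CV}. Our aim is to obtain the same picture for every $p$.

The closest earlier work in terms of method is that of Ortega-Cerd\`a, Radchenko and Seip \cite{ORS}. They show that the extremal function for point evaluation in the Paley-Wiener space $PW^p$ satisfies a differential equation and determines a conformal map with an explicit image. They then compare this map with the one built from $|\sin\pi x|^p$. The function $N$ and the maps $\zeta$ and $Z$ below are our versions of these constructions. For a general weight $\zeta$ is no longer a conformal map, and near a singular point it is not even locally one. We overcome this with an a priori estimate valid at all scales, Proposition \ref{apriori}, whose proof combines duality with Totik's discretisation of potentials \cite{Totik}. We also use two devices from the linear theory. One is the opening of lenses \cite{DKMVZ}. The other is the description of all special points by one model problem, indexed by type and order and equipped with a vanishing lemma, as in \cite{Atkin}.

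\subsection{Statement of results}
We prove the following.
\begin{itemize}
\item[1.] A nonlinear RH problem, which we call the {\em model problem}, is uniquely solvable for every $p$ and every type and order of special point.
\item[2.] Outside microscopic discs around the special points, $P_n$ has explicit asymptotics with an explicit error term.
\item[3.] Inside these discs $P_n$ is described by the model problem.
\item[4.] At regular soft and hard edges the model problem is solved by a conformal map.
\end{itemize}
The precise statements are Theorems \ref{exist}--\ref{combthm}, for which we need some definitions.

Throughout, $\CC_+$ is the upper half plane, and powers and logarithms are principal unless we say otherwise. The letters $c,C$ denote positive constants independent of $n$, and $A\asymp B$ means $cB\le A\le CB$. We set
\begin{equation}
m_p:=\frac1\pi\int_0^\pi|\cos t|^p\,dt,\qquad \gamma_p:=\log\big(2m_p^{1/p}\big).
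\end{equation}
For a signed measure $\lambda$ on $\R$, the equation $\dbar G=\pi\lambda$ means that $G$ differs locally from the Cauchy transform $\int\frac{d\lambda(x)}{z-x}$ by a holomorphic function. We identify a density with its measure.

\subsubsection{The model problem for $(F,Q)$}
\begin{definition}\label{data}
The data of a model problem are an exponent $\alpha>-1/p$ and one of the following.
\begin{itemize}
\item[(i)] {\em Interior type}: $I=\R$, an order $\kappa\in\{1,3,5,\ldots\}$ and a phase $\tau\in\R$.
\item[(ii)] {\em Soft edge type}: $I=\R$ and an order $\kappa\in\{\frac32,\frac72,\frac{11}2,\ldots\}$.
\item[(iii)] {\em Hard edge type}: $I=(-\infty,0]$ and an order $\kappa\in\{\frac12,\frac32,\frac52,\ldots\}$.
\end{itemize}
For $u\in\CC_+$ we put
\begin{align*}
&F_0:=\tfrac12(-iu)^{-\alpha}e^{i\tau+i(-u)^\kappa},&&G_0:=-i,&&\delta:=1&&\mbox{(interior)},\\
&F_0:=\tfrac12u^{-\alpha-\frac1{2p}}e^{i(-u)^\kappa},&&G_0:=u^{-1/2},&&\delta:=\tfrac12&&\mbox{(edge)}.
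\end{align*}
\end{definition}

\subsubsection*{RH problem for $(F,Q)$}
\begin{itemize}
\item[(a)] $F$ is entire, $Q$ is holomorphic in $\CC\setminus I$, and both commute with complex conjugation.
\item[(b)] $\dbar Q=\pi j$, where
\begin{equation}
j(x):=\frac{1}{\pi m_p}|F(x)|^{p-1}\sgn F(x)\,|x|^{\alpha p}\chi_I(x).
\end{equation}
In particular $Q_+-Q_-=-2\pi i j$.
\item[(c)] The function $G:=FQ$ satisfies $\Im G<0$ in $\CC_+$.
\item[(d)] As $u\to\infty$ with $|\arg u-\frac\pi2|\le\frac\pi4$,
\begin{equation}
F=F_0\big(1+\bigO(|u|^{-\delta})\big),\qquad G=G_0\big(1+\bigO(|u|^{-\delta})\big).
\end{equation}
Moreover there is a $C$ such that for $u\in\CC_+$ with $|u|\ge C$,
\begin{equation}\label{poly}
|F/F_0|+|QF_0|\le |u|^C\min(1,\Im u)^{-C}.
\end{equation}
\end{itemize}

\subsubsection{Definitions for the scaling limit}
\begin{definition}
Let $\mu$ be the probability measure on $\Sigma$ which minimises
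\begin{equation}
\iint\log\frac1{|x-s|}\,d\mu(x)d\mu(s)+2\int V\,d\mu .
\end{equation}
Let $g(z):=\int\log(z-x)\,d\mu(x)$ and $\xi:=g-V-\ell$, where the constant $\ell$ is chosen so that $\Re\xi=0$ on the support of $\mu$ and $\Re\xi\le0$ on $\Sigma$; see \cite{ST}.
\end{definition}

\begin{assumptions}\label{ass}
The interval $\Sigma$ is $\R$, $[-1,\infty)$, $(-\infty,1]$ or $[-1,1]$.
\begin{itemize}
\item[(a)] $\omega(x)=\omega_0(x)\prod_{b\in\mathcal B}|x-b|^{\alpha_b}$, where $\mathcal B\subset[-1,1]$ is finite, $\alpha_b>-1/p$, and $\omega_0$ is positive and real analytic on $\Sigma$.
\item[(b)] $V$ is continuous on $\Sigma$, and real analytic except at finitely many points of $(-1,1)$. At infinity $V(x)/\log|x|\to\infty$, and $V'$, $\omega_0$, $\omega_0'$ grow at most polynomially.
\item[(c)] $\mu$ has a density $\rho$ with support $[-1,1]$, and $\Re\xi<0$ on $\Sigma\setminus[-1,1]$.
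\item[(d)] If $V$ is not analytic at $x_*$, then it extends holomorphically to two sectors with vertex $x_*$ around the real axis, one on each side. In their closed upper halves, as $z\to x_*$,
\[
\xi'(z)=-ic_\pm\big(\pm(z-x_*)\big)^{\kappa-1}(1+o(1))
\]
for some $\kappa,c_\pm>0$.
\end{itemize}
\end{assumptions}

Condition (d) is empty for analytic $V$. It is included in order to cover the Freud weights.

\begin{definition}
The set $X$ of {\em special points} consists of $\pm1$, the points of $\mathcal B$, the zeros of $\rho$ in $(-1,1)$ and the points where $V$ is not analytic. An endpoint $\pm1$ is a {\em hard edge} if it is an endpoint of $\Sigma$, and a {\em soft edge} otherwise. Each $x_*\in X$ has an order $\kappa$, defined by $\rho(x)\asymp|x-x_*|^{\kappa-1}$, and an exponent $\alpha$, equal to $\alpha_{x_*}$ if $x_*\in\mathcal B$ and to $0$ otherwise. We put $r_*:=n^{-1/\kappa}$, and $\delta_*:=\frac12$ or $1$ according as $x_*$ is an edge or not.
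\end{definition}

\begin{remark}
The set $X$ is finite. If $V$ is analytic at $x_*\neq-1$, then it is well known \cite{DKM,DKMVZ} that $\kappa$ takes one of the values in Definition \ref{data} and that, for some $c_*>0$,
\begin{equation}\label{xiloc}
\xi(z)=\xi_+(x_*)+i\big(c_*(x_*-z)\big)^\kappa\big(1+\bigO(z-x_*)\big),\qquad z\in\CC_+ .
\end{equation}
The point $-1$ is reduced to the point $1$ by reflection.
\end{remark}

\begin{definition}
Define the Szeg\H{o} function $D$ and the phase $\psi_n$ by
\begin{align}
\log D(z)&:=\frac{\sqrt{z^2-1}}{\pi}\int_{-1}^1\frac{\log\big(\omega(x)(1-x^2)^{\frac1{2p}}\big)}{z-x}\frac{dx}{\sqrt{1-x^2}},\\
\psi_n(x)&:=n\pi\mu([x,1])-\Im\log D_+(x),\qquad x\in(-1,1)\setminus X,
\end{align}
where $\sqrt{z^2-1}\sim z$ at infinity. For small $c>0$ the {\em lens} is
\begin{equation}
\mathcal L:=\{z:\ -1<\Re z<1,\ |\Im z|<c\dist(\Re z,X)\}.
\end{equation}
The functions $w$ and $\psi_n$ are continued analytically into each component of $\mathcal L$. Finally, let
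\begin{equation}
\varepsilon_n(z):=\sum_{x_*\in X}\Big(\frac{r_*}{\min(1,|z-x_*|)}\Big)^{\delta_*}.
\end{equation}
\end{definition}

\subsubsection{Main theorems}
\begin{theorem}\label{exist}
For every $1\le p<\infty$ and all data as in Definition \ref{data}, the model problem has a solution, and $F$ is unique.
\end{theorem}

\begin{theorem}\label{global}
Under Assumptions \ref{ass},
\begin{equation}
E_n=2(\pi m_p)^{1/p}D(\infty)e^{n\ell}\big(1+\bigO(\varepsilon_n(\infty))\big).
\end{equation}
There are a lens $\mathcal L$ and a constant $K$ such that, for large $n$, the following hold uniformly for $z$ at distance at least $Kr_*$ from each $x_*\in X$.
\begin{itemize}
\item[(i)] If $z\notin\mathcal L$, then
\begin{equation}
P_n(z)=e^{ng(z)}\frac{D(\infty)}{D(z)}\big(1+\bigO(\varepsilon_n(z))\big).
\end{equation}
\item[(ii)] If $z\in\mathcal L$, then
\begin{equation}
\frac{P_n(z)w(z)}{E_n}=\frac{1+\bigO(\varepsilon_n(z))}{\big(\pi m_p\sqrt{1-z^2}\big)^{1/p}}\cos\big(\psi_n(z)+\bigO(\varepsilon_n(z))\big).
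\end{equation}
\item[(iii)] If $z$ is the $j$-th largest zero of $P_n$, then $\psi_n(z)=\pi(j-\frac12)+\bigO(\varepsilon_n(z))$.
\end{itemize}
\end{theorem}

The next theorem describes the discs which were left out.

\begin{theorem}\label{local}
Let $x_*\in X\setminus\{-1\}$ be a point where $V$ is analytic. Write $\omega(x)=|x-x_*|^\alpha\omega_*(x)$ and $s_n:=r_*/c_*$. Put $A_n:=\sqrt{2s_n}$ at an edge and $A_n:=\sqrt{1-x_*^2}$ otherwise, and let
\begin{equation}
F_n(u):=\frac{(\pi m_pA_n)^{1/p}s_n^\alpha}{E_n}\big(P_n\omega_*e^{-nV}\big)(x_*+s_nu).
\end{equation}
Let $F$ solve the model problem with the type, order and exponent of $x_*$. At an edge, $F_n\to F$ locally uniformly in $\CC$. At an interior point the same holds along every subsequence on which
\begin{equation}
\tau_n:=\tfrac12\big(\psi_n(x_*+0)+\psi_n(x_*-0)\big)
\end{equation}
converges to $\tau$ modulo $2\pi$.
\end{theorem}

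For the last theorem we define the {\em tooth}
\begin{equation}
T:=\Big\{\zeta:\ |\Im\zeta|<\frac\pi{2p},\ \ e^{p\Re\zeta}\le\cos(p\Im\zeta)\Big\}.
\end{equation}
Its boundary is the curve $-\frac1p\log(1+is)$, $s\in\R$.

\begin{theorem}\label{combthm}
Put $\beta:=\alpha+\frac1{2p}$ and consider the two cases
\begin{align*}
&\mbox{soft edge, }\kappa=\tfrac32,\ \alpha=0:&&\Pi_*:=\CC\setminus\textstyle\bigcup_{k\ge0}(T+i\pi k),&&N:=\tfrac32,\\
&\mbox{hard edge, }\kappa=\tfrac12:&&\Pi_*:=\{\Im\zeta>-\pi\beta\}\setminus\textstyle\bigcup_{k\ge0}(T+i\pi k),&&N:=-\tfrac1{2u}.
\end{align*}
There is a conformal map $\zeta$ of $\CC_+$ onto $\Pi_*$ such that
\begin{equation}\label{zetaas}
\zeta(u)=i(-u)^\kappa-\gamma_p-i\pi\beta+\bigO(|u|^{-1/2}),\qquad u\to i\infty,
\end{equation}
and such that, in the second case, $(0,\infty)$ is the part of $\R$ mapped into the line $\Im\zeta=-\pi\beta$ up to its endpoint. The solution of the model problem is given by
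\begin{equation}\label{Fformula}
\big((-u)^\alpha F(u)\big)^p=-im_pN(u)\frac{e^{p\zeta(u)}}{\zeta'(u)} .
\end{equation}
\end{theorem}

\begin{remark}
The stated conditions fix the remaining M\"obius freedom in $\zeta$. At a hard edge with $\alpha=\frac1{2p}$, the substitution $u=-\pi^2x^2$ turns $|u|^{\alpha p}du$ into a multiple of $x^2dx$. This is the situation of \cite{ORS}, and that case of Theorem \ref{combthm} should be attributed to them.
\end{remark}

\section{Properties of the model problem}

\subsection{Constant jumps}
We will often use the following standard facts about a holomorphic $G$ with $\Im G<0$ in $\CC_+$. Since $\log G$ has bounded imaginary part, $|G|$ takes comparable values at points within a bounded hyperbolic distance. Also,
\begin{equation}\label{herg}
\frac{c\,\Im z}{1+|z|^2}\le\Big|\frac{G(z)}{G(i)}\Big|\le \frac{C(1+|z|^2)}{\Im z}.
\end{equation}

\begin{lemma}\label{maxp}
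Let $h$ be holomorphic near $|z|\le2r$, with $|h(z)|\le M(r/|\Im z|)^m$ on $|z|=2r$. Then $|h|\le C_mM$ on $|z|\le r$. In particular, an entire function bounded by $|z|^C\min(1,|\Im z|)^{-C}$ for large $|z|$ is a polynomial.
\end{lemma}
\begin{proof}
Take $m$ to be an integer and apply the maximum principle to $(z^2-4r^2)^mh(z)$.
\end{proof}

The next lemma plays the role of the Wronskian identity.

\begin{lemma}\label{Nlemma}
Let $f\not\equiv0$ and $W$ be holomorphic near an open interval $J$, with $f$ real and $W$ positive on $J$. Put $y:=fW$ and $\lambda:=a|y|^p$ on $J$, where $a>0$. Suppose that $\dbar Q=\pi\lambda/f$ near $J$, that $Q$ commutes with conjugation, and let $G:=fQ$. Then
\begin{equation}\label{Ndef}
N:=\frac1pG'-G\frac{y'}y
\end{equation}
extends holomorphically across $J$. On each interval between zeros of $f$,
\begin{equation}\label{seq}
\frac{iG_+}{\pi a|y|^p}=1+is,\qquad s\in\R,\qquad s'=\frac{pN}{\pi a|y|^p}.
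\end{equation}
If instead $W=(-z)^\alpha$ and $\lambda=a|y|^p\chi_{x<0}$ near $0$, then $zN$ extends holomorphically across $0$.
\end{lemma}
\begin{proof}
We have $\dbar G=\pi\lambda$. Off the axis, $N$ agrees with the distribution $\frac1p\partial_xG-(f'+fW'/W)Q$. The $\dbar$-derivative of this distribution is $\pi(\frac1p\lambda'-\lambda y'/y)=0$, so it is holomorphic by Weyl's lemma. For the last statement we use
\[
zN=\tfrac1p\partial_x(zG)-\tfrac1pG-(zf'+\alpha f)Q
\]
and the absolute continuity of $x\lambda(x)$. Finally, \eqref{seq} follows from $\Im G_+=-\pi\lambda$ and $(G/y^p)'=pN/y^p$.
\end{proof}

\subsection{The periodic comb}
Let $\Pi:=\CC\setminus\bigcup_{k\in\mathbb Z}(T+i\pi k)$. For $\theta\in\CC_+$ let $\log\cos\theta:=-i\theta-\log2+\log(1+e^{2i\theta})$, and define
\begin{equation}
H(\theta):=pm_p\int_0^\infty\Big(\frac{\cos\theta}{\cos(\theta+it)}\Big)^pdt,\qquad Z(\theta):=\log\cos\theta-\frac1p\log H(\theta).
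\end{equation}

\begin{lemma}\label{periodic}
We have $\Re H>0$ and $Z'=-im_p/H$. The function $Z$ maps $\CC_+$ conformally onto $\Pi$, and it sends $|\theta+\pi k|<\frac\pi2$, $\theta\in\R$, onto $\partial T+i\pi k$. Moreover $\Im Z=-\Re\theta+\bigO(1)$, $\Re Z$ is bounded above for $\Im\theta\le1$, and for $\Im\theta\ge1$,
\begin{equation}\label{Zas}
H=m_p+\bigO(e^{-2\Im\theta}),\qquad Z=-i\theta-\gamma_p+\bigO(e^{-2\Im\theta}).
\end{equation}
\end{lemma}
\begin{proof}
The integrand is bounded by $\cosh^{-p}t$. Hence $H$ is bounded, $\pi$-periodic and continuous up to the axis, and it tends to $m_p$ as $\Im\theta\to\infty$. Being a bounded holomorphic function of $e^{2i\theta}$, it satisfies \eqref{Zas}.

The function $U:=H/\cos^p\theta$ satisfies $U'=ipm_p\cos^{-p}\theta$. Also $U(0)=1$, because $\int_0^\infty\cosh^{-p}t\,dt=1/(pm_p)$. On $(-\frac\pi2,\frac\pi2)$ we therefore have $U=1+is$, where $s$ increases from $-\infty$ to $\infty$. So $\Re H=|\cos\theta|^p$ on $\R$, and $\Re H>0$ in $\CC_+$.

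From $U=e^{-pZ}$ we get $Z'=-im_p/H$, so $\Im Z'<0$. By the Noshiro-Warschawski theorem $Z$ is univalent, and $\Re Z$ increases with $\Im\theta$. This gives the upper bound on $\Re Z$, while the estimate of $\Im Z$ follows from $|\arg H|<\frac\pi2$. The boundary values of $Z$ trace the boundaries of the teeth, and $Z\to\infty$ at the zeros of $\cos\theta$ and at infinity. The image is thus a component of $\CC\setminus\partial\Pi$, and by \eqref{Zas} it is $\Pi$.
\end{proof}

\subsection{Examples}
Some solutions are classical. Each can be read off from Theorem \ref{local} and a known family of polynomials.
\begin{itemize}
\item For all $p$, the interior problem with $\kappa=1$, $\alpha=0$ has $F=\cos(u-\tau)$. The hard edge problem with $\kappa=\frac12$, $\alpha=-\frac1{2p}$ has $F=\cosh\sqrt u$.
\item For $p=1$, the hard edge problem with $\kappa=\frac12$, $\alpha=0$ has $F=u^{-1/2}\sinh\sqrt u$.
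\item For $p=2$, the two cases of Theorem \ref{combthm} give $F=\sqrt\pi\,a^{1/4}\mathrm{Ai}(au)$ with $a=(3/2)^{2/3}$, and $(-u)^\alpha F=\sqrt{\pi/2}\,J_{2\alpha}(\sqrt{-u})$.
\end{itemize}

\subsection{The vanishing lemma: uniqueness in Theorem \ref{exist}}
\begin{lemma}\label{zeros}
For any solution of the model problem, the zeros of $F$ are simple and lie in the interior of $I$. At a hard edge $G(u)=\int\frac{F(x)j(x)}{u-x}dx$.
\end{lemma}
\begin{proof}
By (c) the zeros are real. By (b), $Q(x+it)=o(1/t)$ as $t\downarrow0$ for each real $x$. A multiple zero at $x$ would therefore give $G(x+it)=o(t)$, contrary to \eqref{herg}.

At a hard edge the formula for $G$ follows from the Herglotz representation and $G(it)=\bigO(t^{-1/2})$. So $G$ is positive and decreasing on $(0,\infty)$. Since $Q$ is finite there and $Q(t)=o(1/t)$ as $t\downarrow0$, the function $F$ has no zero in $[0,\infty)$.
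\end{proof}

\begin{lemma}[Vanishing Lemma]\label{vanish}
If $(F_1,Q_1)$ and $(F_2,Q_2)$ solve the same model problem, then $F_1-F_2\equiv0$.
\end{lemma}
\begin{proof}
Let $\Omega:=(F_1-F_2)(Q_1-Q_2)$. Then $\dbar\Omega=\pi\sigma$ with $\sigma:=(F_1-F_2)(j_1-j_2)$. This density is non-negative, because $|t|^{p-1}\sgn t$ is non-decreasing. By (d), $\Omega=\bigO(|u|^{-3/2})$ in sectors around the imaginary axis, and $|\Omega|\le C|u|^{C}\min(1,|\Im u|)^{-C}$ for large $|u|$.

Let $k_a(u):=\big(a^2/(u^2+a^2)\big)^m$ with $m$ large and fixed. Let $\chi$ be a smooth compactly supported function on $\CC$, equal to $1$ near $0$ and non-negative on $\R$, such that $\dbar\chi$ vanishes to high order on $\R$. We test $\dbar\Omega=\pi\sigma$ against $\chi(u/M)k_a(u)$. The term containing $\dbar\chi$ is $\bigO(M^{C+1-2m})$, so it disappears as $M\to\infty$. What remains gives
\begin{equation}
\int k_a\,\sigma\,dx\le\Big|\sum_\pm\operatorname*{Res}_{u=\pm ia}k_a\Omega\Big|=\bigO(a^{-1/2}),
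\end{equation}
where the residues are estimated on circles of radius $a/2$. Letting $a\to\infty$ we find $\sigma=0$. If $p>1$ this forces $F_1=F_2$ on $I$.

If $p=1$ it gives $j_1=j_2$ almost everywhere. Then $F_1(Q_1-Q_2)$ is entire, is a polynomial by Lemma \ref{maxp}, and tends to $0$ along the imaginary axis. Hence $Q_1=Q_2$. The functions $F_1$ and $F_2$ have the same sign changes on $I$, so by Lemma \ref{zeros} they have the same zeros. Thus $F_1/F_2=G_1/G_2$ is entire. It is a polynomial by \eqref{herg} and Lemma \ref{maxp}, and it equals $1$ by (d).
\end{proof}

Existence will be proved in Section \ref{sec:local}.

\section{Asymptotic analysis of the extremal polynomials}

\subsection{The RH problem for $(P,Q)$}
We write $P:=P_n$ and $E:=E_n$, and we set
\begin{equation}
y:=\frac{Pw}{E},\qquad \lambda:=|y|^p\chi_\Sigma,\qquad G(z):=\int\frac{\lambda(x)\,dx}{z-x}.
\end{equation}
Thus $\lambda$ is a probability density and $\Im G<0$ in $\CC_+$. By \eqref{ortho}, $\lambda/P$ annihilates all polynomials of degree less than $n$. It follows that $P$ has $n$ simple zeros in the interior of $\Sigma$. It also follows that for every non-zero polynomial $R$ of degree at most $n$,
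\begin{equation}\label{Qrep}
Q(z):=\int\frac{\lambda(x)}{P(x)}\frac{dx}{z-x}=\frac1{R(z)}\int\frac{R(x)\lambda(x)}{P(x)}\frac{dx}{z-x}.
\end{equation}
Taking $R=P$ gives $G=PQ$. In particular $G$ vanishes at the zeros of $P$, and Lemma \ref{Nlemma} applies on each component of $(-1,1)\setminus X$. From now on $N$ denotes the function \eqref{Ndef}.

\subsection{Transformation to constant jumps and normalisation}
In $\CC_+$ define
\begin{align}
f&:=E^{-1}Pe^{-n(g-\ell)}D,\\
\Psi&:=\log(iG)+\tfrac12\log(1-z^2),\\
\Phi&:=\log f-\tfrac1p\Psi+\log\big(2(\pi m_p)^{1/p}\big).
\end{align}
Here $\log P$ is the sum of the principal logarithms of the factors of $P$, and $e^\Psi=G\sqrt{z^2-1}$. Our goal is to show that $\Phi$ and $\Psi$ are small.

Above each component of $(-1,1)\setminus X$ we take $\log w$ to be real on that component, and we put
\begin{equation}
\zeta:=\log y-\frac1p\log\frac{iG}\pi,\qquad\mbox{so that}\qquad \zeta'=-\frac NG .
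\end{equation}
Suppose that $x$ has exactly $k$ zeros of $P$ to its right. Then \eqref{seq} reads
\begin{equation}\label{zetabdry}
\zeta_+(x)=i\pi k-\tfrac1p\log(1+is(x))\in\partial T+i\pi k .
\end{equation}
The continuation of $i\psi_n$ into $\CC_+$ is $n\xi+\log\omega+\frac1{2p}\log(1-z^2)-\log D$. Therefore
\begin{equation}\label{zetaPhi}
\zeta=i\psi_n-\gamma_p+\Phi .
\end{equation}
Finally, the Szeg\H{o} function of $|x-b|$ is $(z-b)/(z+\sqrt{z^2-1})$, and $\omega_0$ is analytic. So on bounded sets
\begin{equation}\label{Dsize}
|D(z)|\asymp|z^2-1|^{\frac1{2p}}\prod_{b\in\mathcal B}|z-b|^{\alpha_b}.
\end{equation}

\subsection{An a priori estimate at all scales}
\begin{lemma}\label{upper}
If $0<\dist(z,[-1,1])\le r$, then
\begin{equation}
|f(z)|^p\le C|z^2-1|^{1/2}\int_{-1}^1\frac{r\,\lambda(x)}{|z-x|^2}\,dx .
\end{equation}
\end{lemma}
\begin{proof}
Let $h_z$ be the harmonic measure of $\overline\CC\setminus[-1,1]$ at $z$. Its density is at most $|z^2-1|^{1/2}/(\pi|z-x|\sqrt{1-x^2})$. By Beurling's estimate $h_z(\{|x-z|>tr\})\le Ct^{-1/2}$, so $\int\log(|z-x|/r)\,dh_z\le C$.

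The function $\log|f|-\log|D|$ is subharmonic, $\log|D|$ is the integral of its boundary values, and $|f|^p=\lambda\sqrt{1-x^2}$ on $[-1,1]$. Jensen's inequality now gives
\[
p\log|f(z)|\le\int\log\Big(\frac{r|f|^p}{|z-x|}\Big)dh_z+C\le\log\int\frac{r|f|^p}{|z-x|}\,dh_z+C .\qedhere
\]
\end{proof}

For the lower bound we need test polynomials which are concentrated at a given scale.

\begin{lemma}\label{test}
Fix $\epsilon>0$ and $m\in\mathbb N$. Let $x_*\in X$, $r:=|z-x_*|\in[r_*,4]$ and $\Im z\ge\epsilon r$. For large $n$ there is a polynomial $R$ of degree $n-m$ such that
\begin{equation}
|R(z)|\ge c\,\frac{e^{n\Re g(z)}}{r^m},\qquad |R(x)|\le C\frac{e^{n\Re g(x)}}{(r+|x-x_*|)^m},\quad x\in\R .
\end{equation}
\end{lemma}
\begin{proof}
Choose a constant $A$ such that $J:=[x_*-Ar,x_*+Ar]\cap[-1,1]$ has $n\mu(J)\ge2m$. Let $\sigma:=\mu|_J/\mu(J)$ and $\nu:=n\mu-m\sigma$. The density of $\nu$ lies between $n\rho/2$ and $n\rho$. Since $\rho$ has power behaviour at finitely many points, there is an $a\ge1$ such that
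\begin{equation}\label{doubling}
c\Big(\frac{|J_1|}{|J_2|}\Big)^a\le\frac{\nu(J_1)}{\nu(J_2)}\le C\Big(\frac{|J_1|}{|J_2|}\Big)^{1/a}
\end{equation}
for all intervals $J_1\subset J_2\subset[-1,1]$. The same holds for $\mu$, and it implies
\begin{equation}\label{sigmapot}
\int\log|s-t|\,d\sigma(t)=\log(r+|s-x_*|)+\bigO(1),\qquad s\in\CC .
\end{equation}

Divide $[-1,1]$ into consecutive intervals $I_1,\ldots,I_{n-m}$ of $\nu$-measure one. Let $t_j:=\int_{I_j}t\,d\nu$ and $R(s):=\prod_j(s-t_j)$. Fix $s\in\CC$, let $I_i$ be an interval nearest to $s$, and put
\[
e_j:=\log|s-t_j|-\int_{I_j}\log|s-t|\,d\nu(t).
\]
By Taylor's formula $|e_j|\le|I_j|^2/\dist(s,I_j)^2$.

Let $L_j$ be the length of the convex hull of $I_i\cup I_j$. By \eqref{doubling}, $|I_i|+|I_j|\le CL_j|i-j|^{-1/a}$. Hence $\dist(s,I_j)\ge L_j/2$ once $|i-j|\ge C_0$. On either side of $I_i$, the $L_j$ with $2^l\le|i-j|<2^{l+1}$ are comparable, again by \eqref{doubling}. So the sum of $|I_j|/L_j$ over such $j$ is bounded, and the sum of $|e_j|$ over them is $\bigO(2^{-l/a})$. It follows that $\sum_{|i-j|\ge C_0}|e_j|\le C$.

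For the remaining $j$, \eqref{doubling} gives
\[
\int_{I_j}\log|s-t|\,d\nu=\log\big(|I_j|+\dist(s,I_j)\big)+\bigO(1),
\]
so $e_j\le C$. When $s=z$ these intervals lie near $J$ and have length $\bigO(r)$, because $\nu(J)\ge1$. As $\Im z\ge\epsilon r$, we then have $|e_j|\le C$. Summing over $j$ and using \eqref{sigmapot} proves the lemma.
\end{proof}

\begin{proposition}\label{apriori}
Fix $\epsilon>0$. If $x_*\in X$, $r:=|z-x_*|\in[r_*,4]$ and $\Im z\ge\epsilon r$, then $|\Re\Phi(z)|\le C$.
\end{proposition}
\begin{proof}
We must show that $|f|^p\asymp|G\sqrt{z^2-1}|$. The upper bound follows from Lemma \ref{upper}, since
\begin{equation}\label{Poisson}
\int\frac{r\,\lambda(x)}{|z-x|^2}\,dx\le\epsilon^{-1}|G(z)| .
\end{equation}

For the lower bound, take $m>\alpha+4$ and insert the polynomial of Lemma \ref{test} into \eqref{Qrep}. Put $k(x):=r/(r+|x-x_*|)$. Since $|\lambda/P|=|y|^{p-1}w/E$ and $|z-x|\ge\epsilon r$, we obtain
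\begin{equation}
|Q(z)|\le\frac{Ce^{n\ell-n\Re g(z)}}{Er}\int_\Sigma\omega\, e^{n\Re\xi}k^m|y|^{p-1}dx .
\end{equation}
We have $\Re\xi\le0$ on $\Sigma$, and $\omega e^{\Re\xi}\in L^p(\Sigma)$. Hence $\|\omega e^{n\Re\xi}k^{m-2}\|_p\le Cr^{\alpha+1/p}$. By \eqref{Poisson}, $\int k^2\lambda\,dx\le Cr|G(z)|$. H\"older's inequality therefore gives
\begin{equation}
\frac{|G(z)|}{|P(z)|}=|Q(z)|\le\frac{Ce^{n\ell-n\Re g(z)}}{E}\,r^\alpha|G(z)|^{1-1/p}.
\end{equation}
By \eqref{Dsize}, $|D(z)|\asymp r^\alpha|z^2-1|^{1/(2p)}$, and the lower bound follows.
\end{proof}

\subsection{Outside the support}
We state the next lemma at $x_*=1$. The same holds at $-1$.

\begin{lemma}\label{outside}
There is a $K_0$ with the following properties, for $r\ge K_0r_*$ and $\Lambda:=n\min(r,1)^\kappa$.
\begin{itemize}
\item[(i)] $P$ has no zeros in the disc $B_r:=\{|z-1-r|\le r/4\}$.
\item[(ii)] On $B_r\cap\R$ we have $\arg G_+=\bigO(e^{-c\Lambda}(1+r)^{-2})$. The same bound holds for the H\"older-$\frac12$ seminorm of $\arg G_+$ in the variable $x/r$.
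\item[(iii)] If $r\le1$, then $\Phi=\bigO(1)$ and $\Psi=\Psi(1+ir)+\bigO(1)$ on the upper half of the disc $|z-1-r|\le r/5$.
\end{itemize}
\end{lemma}
\begin{proof}
Let
\[
q(r):=\int_{-1}^1\frac{r\,\lambda(x)\,dx}{r^2+(1-x)^2},\qquad G_r(z):=\int_{x\le1+r/2}\frac{\lambda(x)\,dx}{z-x}.
\]
Then $q(r)\le|G(1+ir)|$, and $q(t)\le(t/r+r/t)q(r)$ for all $t>0$. The function $G_r$ is holomorphic, with positive real part, for $\Re z>1+r/2$, and $\Re G_r\ge cq(r)$ on $B_r$. At a hard edge $G=G_r$.

At a soft edge, Lemma \ref{upper} and \eqref{Dsize} give $|y(z)|^p\le Cq(|z-1|)e^{pn\Re\xi(z)}$ near $1$, in a narrow sector around $(1,\infty)$. In this sector $\Re\xi\le-c|z-1|^\kappa$, and Cauchy's estimate bounds $y'$ as well. Further out $\Re\xi(x)\le-c\log(1+x)$ with a fixed $c>0$. There we bound $P$ by Lemma \ref{upper}, and $P'$ by Cauchy's estimate on discs of radius $1/n$, and we use the polynomial growth in Assumptions \ref{ass}(b). Altogether, for $x=1+t$ with $t\ge r/2$,
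\begin{equation}
\lambda(x)+t|\lambda'(x)|\le Cq(r)e^{-cn\min(t,1)^\kappa}(1+t)^{-4}.
\end{equation}
Consequently $G-G_r=\bigO(q(r)e^{-c\Lambda}(1+r)^{-2})$ on $B_r$, including the boundary values on $\R$ and their scaled H\"older seminorms. For large $K_0$ this proves (ii) and shows that $G\ne0$ on $B_r$. Since $G$ vanishes at the zeros of $P$, we obtain (i).

The function $\log G_r$ has bounded imaginary part, so $|G|\asymp|G(1+ir)|$ on $B_r$. This gives the estimate for $\Psi$. Next, the function
\[
\log f-\tfrac1p\log\big(r^{1/2}|G(1+ir)|\big)
\]
is holomorphic in $B_r$ and real on the axis. Its real part is bounded above by Lemma \ref{upper}, and it is bounded below at $1+r+ir/8$ by Proposition \ref{apriori}. By Harnack's inequality the function is bounded on the smaller disc. Hence so is $\Phi$.
\end{proof}

\subsection{Opening the lens}
\begin{proposition}\label{lens}
There are $c_1,K_0>0$ with the following property. Let $x_0\in(-1,1)$, let $x_*$ be a nearest special point, and suppose that $d:=|x_0-x_*|\ge K_0r_*$. Then on the disc $|z-x_0|<c_1d$ there is a holomorphic function $\theta$, real on the axis, such that $\zeta=Z\circ\theta$ on the upper half. With $\Lambda:=nd^\kappa$ it satisfies
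\begin{equation}\label{thetabds}
|\theta'|\asymp\frac\Lambda d,\qquad \Big|\frac N{\theta'}\Big|\asymp|G(x_0+id)|,\qquad |\arg\theta'|,\ \Big|\arg\frac N{\theta'}\Big|\le\frac\pi4 .
\end{equation}
\end{proposition}
\begin{proof}
We argue by contradiction. It suffices to take any sequence of pairs $(n,x_0)$ with $\Lambda\to\infty$, and to find a subsequence along which the conclusions hold with fixed constants. We use the variable $u:=(z-x_0)/d$ and shrink the disc in $u$ finitely many times.

{\em Step 1: the macroscopic limit.} Continue $\xi$ across the axis by reflection. By \eqref{xiloc} and Assumptions \ref{ass}(d), we may assume that $n(\xi(z)-\xi_+(x_0))/\Lambda$ converges on a fixed disc to a holomorphic function $\tilde\xi(u)$, with $i\tilde\xi'>0$ on the axis. By \eqref{herg} we may assume that $G/g_0$, where $g_0:=|G(x_0+id)|$, converges in $\CC_+$ to some $\tilde G\not\equiv0$. By \eqref{zetaPhi}, \eqref{Dsize} and Proposition \ref{apriori}, $\zeta/\Lambda$ converges to $\tilde\xi$ on compact subsets of the upper half disc, after subtraction of imaginary constants.

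Lemma \ref{upper} with $r=d$ gives $|y|^p\le g_0e^{C\Lambda}|\Im u|^{-2}$, and Lemma \ref{maxp} removes the last factor. So the subharmonic functions $\Lambda^{-1}\log(|y|/g_0^{1/p})$ are bounded above. Off the axis they converge to $|\Re\tilde\xi|$. It follows that the zero counting measures of $y$, divided by $\Lambda$, converge weakly to $\frac1\pi i\tilde\xi'(u)\,du$. It also follows that on a smaller disc $\log y$ is the sum of $\bigO(\Lambda)$ terms $\log(u-u_j)$ and a holomorphic function with derivative $\bigO(\Lambda)$.

We draw two conclusions. First, $d\,y'/y=\bigO(\Lambda/|\Im u|)$. Second, since the limiting measure has no atoms and $\arg G$ is bounded, the convergence of $\Im\zeta/\Lambda$ is uniform up to the real axis.

{\em Step 2: $N$ does not vanish.} By \eqref{Ndef} and Step 1, the holomorphic function $Nd/(\Lambda g_0)$ is $\bigO(|\Im u|^{-2})$. By Lemma \ref{maxp} it is bounded. Since $N=-G\zeta'$, it converges to a function $\tilde N$ which equals $-\tilde G\tilde\xi'$ above the axis. Thus $i\tilde G=\tilde N/(i\tilde\xi')$ extends holomorphically across the axis and is real there. By reflection its real part is non-negative on the whole disc. As $\tilde G\not\equiv0$, the minimum principle gives $\tilde N(0)>0$.

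From now on we work in a disc where $|\arg N|$ is small. By \eqref{seq}, $s$ increases from $-\infty$ to $\infty$ between consecutive zeros of $P$. Moreover $\Re\zeta\to-\infty$ at each zero, because $(e^{-p\zeta})'=ipN/(\pi y^p)$ and $p\ge1$.

{\em Step 3: $\zeta$ takes values in $\Pi$.} The function $t:=\int_{x_0}^zN\,dz$, divided by $\Lambda g_0$, is a real conformal coordinate on a fixed disc. Above the axis, $d\zeta/dt=-1/G$ has negative imaginary part. Hence $\Im\zeta$ strictly decreases along horizontal lines of the $t$-plane. Each level curve of $\Im\zeta$ is a graph over $\Im t$, and along it $\Re\zeta$ increases with $\Im t$.

Take a small square in this coordinate whose base lies on the real axis and is centred at $0$. By Step 1, the values of $\Im\zeta$ on its vertical sides avoid the values taken on a smaller fixed half disc $B_+$. So the level curve through a point $z\in B_+$, followed downwards, stays in the square and approaches its base.

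We may assume that $|\Im\zeta(z)-\pi k|<\frac\pi{2p}$ for some $k$, since otherwise $\zeta(z)\in\Pi$. By \eqref{zetabdry}, $\Im\zeta$ is continuous and strictly decreasing on the base between zeros of $P$. At a zero, the cluster values of this bounded harmonic function lie between its one-sided limits. They therefore lie in an interval $[\pi l+\frac\pi{2p},\pi(l+1)-\frac\pi{2p}]$ with $l\in\mathbb Z$. So the curve ends at a point which is not a zero. This point is mapped to the point of $\partial T+i\pi k$ at the same height as $\zeta(z)$. Since $\Re\zeta$ is larger at $z$, we conclude that $\zeta(z)\in\Pi$.

{\em Step 4: reflection.} Put $\theta:=Z^{-1}\circ\zeta$ on $B_+$. As $z$ approaches the axis, $\zeta$ leaves every compact subset of $\Pi$, while $\Im\zeta$ stays bounded and $\Re\zeta$ stays bounded above. By Lemma \ref{periodic}, $\Im\theta\to0$, so $\theta$ extends across the axis by reflection.

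On compact subsets of $B_+$ we have $\Re\zeta\ge c\Lambda$. There \eqref{Zas} shows that $\theta/\Lambda\to i\tilde\xi$, after subtraction of real constants. The functions $\Im\theta/\Lambda$ are positive and harmonic in $B_+$ and vanish on the axis, so they form a normal family. The convergence therefore holds on the full disc. In particular $N/(g_0\theta')\to i\tilde G$, and \eqref{thetabds} holds on a small disc.
\end{proof}

Fix a lens $\mathcal L$ with $c<\min(c_1,1)/2$. Away from discs of radius $2K_0r_*$ around the special points, $\theta=Z^{-1}\circ\zeta$ is a single holomorphic function on each component of $\mathcal L$. From $\zeta'=-N/G$ and $Z'=-im_p/H$ we obtain the exact formulae
\begin{equation}\label{exact}
iG=\frac{N}{\theta'}\frac{H(\theta)}{m_p},\qquad y=\Big(\frac N{\pi m_p\theta'}\Big)^{1/p}\cos\theta .
\end{equation}
The first holds above the axis and the second throughout. We open the lens by replacing $\Psi$ and $\Phi$, in the upper half of $\mathcal L$, with
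\begin{equation}
\widehat\Psi:=\log\frac{N\sqrt{1-z^2}}{\theta'},\qquad \widehat\Phi:=-i(\theta+\psi_n).
\end{equation}
Elsewhere in $\CC_+$ we put $\widehat\Psi:=\Psi$ and $\widehat\Phi:=\Phi$. Both functions are extended to the lower half plane by conjugation.

\subsection{The small norm problem: proof of Theorem \ref{global}}\label{sec:small}
Remove the discs $|z-x_*|\le 2K_0r_*$. Let $\Upsilon$ consist of their boundary circles, the remaining part of $\partial\mathcal L$, and the remaining real rays beyond the soft edges. Put
\[
S_1:=\widehat\Psi,\qquad S_2:=\widehat\Phi/\sqrt{z^2-1}.
\]

\subsubsection*{RH problem for $S_1$ and $S_2$}
\begin{itemize}
\item[(a)] $S_1$ and $S_2$ are holomorphic outside the discs and off $\Upsilon$, and they tend to $0$ at infinity.
\item[(b)] Across $\partial\mathcal L$ the jumps of $\widehat\Psi$ and $\widehat\Phi$ are $\bigO(e^{-c\Lambda})$, where $\Lambda=n|z-x_*|^\kappa$ and $x_*$ is a nearest special point. Across the rays they obey the bounds of Lemma \ref{outside}(ii).
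\item[(c)] On the circle around $x_*$, each of $S_1,S_2$ is the sum of a function holomorphic in the disc and an error. The error is $\bigO(1)$ for $S_1$ and $\bigO(r_*^{\delta_*-1})$ for $S_2$.
\end{itemize}

We verify these properties. Inside the lens both $S_1$ and $S_2$ are real on the axis, so they have no jump there. Together with Lemma \ref{outside} this gives (a). On $\partial\mathcal L\cap\CC_+$ we have $\Im\theta\ge c\Lambda$ by \eqref{thetabds}. So (b) follows from \eqref{Zas}, \eqref{zetaPhi}, \eqref{exact} and Lemma \ref{outside}.

For (c), note that $\Lambda$ is bounded on the circles. On the arcs inside the lens, $\widehat\Psi$ and $\widehat\Phi$ have bounded oscillation by \eqref{thetabds}. On the arcs away from the axis, $\Psi$ has bounded oscillation because $\Im\Psi$ is bounded, and $\Phi$ has bounded oscillation by Proposition \ref{apriori}. The remaining arcs are covered by Lemma \ref{outside}(iii). So on the upper half circle
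\[
\widehat\Psi=a_1+\bigO(1),\qquad \widehat\Phi=ia_2+\bigO(1),
\]
with real constants $a_1,a_2$. At an edge we may take $a_2=0$, by Lemma \ref{outside}(iii). At an interior point $a_2$ contributes $a_2/\sqrt{1-z^2}$ to $S_2$ on the whole circle, and this is holomorphic in the disc. This proves (c).

By Cauchy's formula, $S_1$ and $S_2$ are the Cauchy integrals over $\Upsilon$ of their jumps and of their values on the circles. Suppose that $|z-x_*|\ge4K_0r_*$ for all $x_*$. The holomorphic parts in (c) contribute nothing. The errors in (c) contribute $\bigO(r_*/|z-x_*|)$ to $S_1$ and $\bigO(r_*^{\delta_*}/|z-x_*|)$ to $S_2$. The jumps in (b) contribute no more than this, since
\[
\int_{r_*}^\infty e^{-cnt^\kappa}t^{\delta-1}\,dt=\bigO(r_*^\delta),\qquad \delta>0 .
\]
These bounds are uniform up to the contour. Indeed $\partial\mathcal L$ can be moved, and on the rays the jumps are H\"older continuous at their natural scale. We conclude that
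\begin{equation}\label{small}
\widehat\Psi(z)=\bigO(\varepsilon_n(z)),\qquad \widehat\Phi(z)=\bigO(\varepsilon_n(z)).
\end{equation}

Outside the lens, \eqref{small} says that $2(\pi m_p)^{1/p}f=1+\bigO(\varepsilon_n)$. At $z=\infty$ this is the formula for $E_n$, and (i) follows. Inside the lens, (ii) follows from \eqref{exact}. Finally, by \eqref{zetabdry} and Lemma \ref{periodic}, $\theta=-\pi(j-\frac12)$ at the $j$-th largest zero. This gives (iii). \qed

\section{Asymptotics near special points: proof of Theorems \ref{exist} and \ref{local}}\label{sec:local}
Let $z=x_*+s_nu$. At an interior point we pass to a subsequence on which $\tau_n\to\tau$ modulo $2\pi$. Put
\[
G_n(u):=A_nG(z),\qquad Q_n:=G_n/F_n .
\]
Since $A_n\lambda(z)=|F_n(u)|^p|u|^{\alpha p}\chi_I(u)/(\pi m_p)$ for real $u$, the pair $(F_n,Q_n)$ satisfies conditions (a)--(c) of the model problem on discs which exhaust $\CC$.

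From the explicit form of $D$ we have, as $z\to x_*$ in $\CC_+$,
\begin{equation}
\frac{D(z)}{\omega_*(x_*)}\sim\begin{cases}2^{\frac1{2p}}(z-1)^{\alpha+\frac1{2p}},&x_*=1,\\[2pt] (1-x_*^2)^{\frac1{2p}}\big(-i(z-x_*)\big)^\alpha e^{i\chi},&\mbox{otherwise},\end{cases}
\end{equation}
where $\chi=n\pi\mu([x_*,1])-\tau_n$ does not depend on $n$. By \eqref{xiloc}, $n(\xi(z)-\xi_+(x_*))\to i(-u)^\kappa$. Also $\varepsilon_n(z)=\bigO(|u|^{-\delta})+o(1)$ on bounded sets of $u$.

Fix a large constant $C_1$. For $u\in\CC_+$ with $|u|\ge C_1$ and $z$ outside the lens, \eqref{small} now gives
\begin{equation}\label{Fnas}
\frac{F_n}{F_0}=1+\bigO(|u|^{-\delta})+o(1),\qquad \frac{G_n}{G_0}=1+\bigO(|u|^{-\delta})+o(1).
\end{equation}
Here and below the $o(1)$ terms are uniform on bounded sets, and the other constants do not depend on the set. In the lens we use \eqref{exact}, the bounds $\sinh\Im\theta\le|\cos\theta|\le\cosh\Im\theta$, and the estimate $\Im\theta\ge c|u|^{\kappa-1}\Im u$ from \eqref{thetabds}. These give
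\begin{equation}\label{Fnlens}
c\min\big(1,|u|^{\kappa-1}\Im u\big)\le|F_n/F_0|\le C .
\end{equation}

By the maximum principle the $F_n$ are locally bounded. By \eqref{herg} and \eqref{Fnas} the $G_n$ form a normal family in $\CC_+$. Along a subsequence they converge to $F$ and $G$, and we put $Q:=G/F$. Conditions (a), (c) and (d) follow from \eqref{herg}, \eqref{Fnas} and \eqref{Fnlens}.

It remains to check (b). The densities $j_n$ built from $F_n$ converge to $j$ in $L^1_{\rm loc}$. For large $M$, the function
\[
Q_n(u)-\int_{-3M}^{3M}\frac{j_n(x)}{u-x}\,dx
\]
is holomorphic in $|u|<3M$. On $|u|=2M$ it is bounded by $C_M|\Im u|^{-C}$. By Lemma \ref{maxp} it converges to a holomorphic function on $|u|<M$, and this is (b).

So every subsequential limit solves the model problem. By Lemma \ref{vanish} all these limits coincide, and Theorem \ref{local} follows.

To finish the proof of Theorem \ref{exist} we realise all data by a weight. In each case below $V$ is the polynomial which agrees with $\Re g$ on $[-1,1]$, and $\omega=|x-x_*|^\alpha$.
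\begin{itemize}
\item For a hard edge of order $k+\frac12$, take $\Sigma=[-1,1]$ and $\rho\propto(1-x)^k/\sqrt{1-x^2}$.
\item For a soft edge of order $k+\frac12$, so that $k$ is odd, take the same $\rho$ and $\Sigma=[-1,\infty)$. Then $\xi'$ is a positive multiple of $(1-z)^k/\sqrt{z^2-1}$, so $\xi<0$ on $(1,\infty)$.
\item For an interior point of order $2k+1$, take $\Sigma=[-1,1]$, $x_*=0$ and $\rho\propto x^{2k}/\sqrt{1-x^2}$. Choose a subsequence on which $\tau_n$ converges modulo $2\pi$. Multiplying $\omega$ by $e^{tx}$ adds $t$ to $\tau_n$, so every phase occurs. \qed
\end{itemize}

\section{The Airy and Bessel combs: proof of Theorem \ref{combthm}}
Let $(F,Q)$ be the solution obtained in Section \ref{sec:local}. Put $Y:=(-u)^\alpha F$ and
\begin{equation}
\zeta:=\log Y-\tfrac1p\log(im_pG),
\end{equation}
where $\log F$ is real to the right of the largest zero $u_1$. This is the limit of the functions $\zeta$ of Section 3. By \eqref{zetaPhi} and \eqref{small} it satisfies \eqref{zetaas}, with the same asymptotics everywhere outside the lens. In the lens $|\Im\zeta|\ge c|u|^\kappa-C$, by Lemma \ref{periodic}. Hence $\zeta\to\infty$ as $u\to\infty$ in $\CC_+$.

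Let $B:=1$ at a soft edge and $B:=-u$ at a hard edge, and form the function \eqref{Ndef} from $G$ and $Y$. By Lemma \ref{Nlemma}, $BN$ is entire. By \eqref{poly} and \eqref{herg}, the harmonic function $\log|F/F_0|$ is $\bigO(\log|u|+|\log\Im u|)$ for large $|u|$. So $Y'/Y$ obeys a bound of the form \eqref{poly}, and $BN$ is a polynomial by Lemma \ref{maxp}. Along the imaginary axis
\[
N\sim-G_0\frac{d}{du}\,i(-u)^\kappa .
\]
Thus $N$ is the function in the statement of the theorem. Formula \eqref{Fformula} is then a restatement of $\zeta'=-N/G$.

We have $\Im(BG)<0$ in $\CC_+$. At a hard edge this follows from the representation in Lemma \ref{zeros}, in which $x\le0$. As $BN$ is a positive constant, $\Im\zeta'<0$, and $\zeta$ is univalent.

It remains to follow the boundary. By \eqref{seq}, the interval between the $k$-th and $(k+1)$-th largest zeros is mapped onto $\partial T+i\pi k$, and $\zeta\to\infty$ at the zeros. At a soft edge $F$ decays at $+\infty$, so $s$ runs through all of $\R$ on $(u_1,\infty)$. This interval is therefore mapped onto $\partial T$.

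At a hard edge, on $(0,\infty)$ we have $\Im\zeta=-\pi\beta$ and $\zeta'>0$. Near $0$ the derivative of $e^{-p\zeta}$ is asymptotic to a non-zero multiple of $(-u)^{-1-\alpha p}$. If $\alpha\ge0$, then $\Re\zeta\to-\infty$ at $0$. So $(u_1,0)$ covers all of $\partial T$, and $(0,\infty)$ covers the whole line $\Im\zeta=-\pi\beta$. If $\alpha<0$, then $\zeta$ is continuous at $0$, and the two arcs meet where this line crosses $\partial T$.

In each case the boundary of the image is $\partial\Pi_*$. By \eqref{zetaas} the image is $\Pi_*$. \qed

\section{Example applications}
In this section $u_1>u_2>\cdots$ denote the zeros of the relevant model function, and $x_{1,n}>x_{2,n}>\cdots$ denote the zeros of the extremal polynomial. At an edge, Theorems \ref{global}(iii) and \ref{local} give
\begin{equation}
|u_j|^\kappa=\pi\Big(j-\frac12+\alpha+\frac1{2p}\Big)+\bigO\big(j^{-\frac1{2\kappa}}\big).
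\end{equation}

\subsection{Legendre and Jacobi weights}
Let $V=0$ and $w=(1-x)^a(1+x)^b$ on $[-1,1]$, with $a,b>-1/p$. Both edges are hard, with $\kappa=\frac12$, and $c_*=2$. For $x=\cos\vartheta$ we find
\begin{equation}
\psi_n=\Big(n+a+b+\frac1p\Big)\vartheta-\pi\Big(a+\frac1{2p}\Big),\qquad \varepsilon_n\asymp\frac1{n\sin\vartheta}.
\end{equation}
For the Legendre weight $w=1$, Theorem \ref{global} becomes
\begin{equation}
\frac{P_n(\cos\vartheta)}{E_n}=\frac{\cos\big((n+\frac1p)\vartheta-\frac\pi{2p}\big)+\bigO\big((n\sin\vartheta)^{-1}\big)}{(\pi m_p\sin\vartheta)^{1/p}},
\end{equation}
with $E_n=2^{1-n-1/p}(\pi m_p)^{1/p}(1+\bigO(n^{-1}))$. At $p=2$ this is Laplace's formula, and at $p=1$ it reproduces the Chebyshev polynomials of the second kind. Theorem \ref{local} supplies the Mehler-Heine formula, and with it
\begin{equation}
x_{j,n}=1+\frac{u_j}{2n^2}+o(n^{-2}).
\end{equation}
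Taking $p=2s+2$ we obtain the asymptotics of all nodes of the Gauss-Tur\'an formula with multiplicity $2s+1$.

\subsection{The largest zeros for Freud weights}
Consider the fixed weight $e^{-|x|^a}$ on $\R$, with $a>1$. Let
\[
b_a:=\frac{\sqrt\pi\,\Gamma(a/2)}{2\,\Gamma((a+1)/2)}.
\]
Rescaling $x$ by $(b_an)^{1/a}$ gives $V=b_a|x|^a$, whose equilibrium density is the Ullman density \cite{ST},
\begin{equation}
\rho(x)=\frac a\pi\int_{|x|}^1\frac{t^{a-1}\,dt}{\sqrt{t^2-x^2}} .
\end{equation}
It is positive and H\"older continuous at the origin, so Assumptions \ref{ass}(d) holds there with $\kappa=1$. The edges are soft, with $\kappa=\frac32$ and $c_*^{3/2}=2\sqrt2\,a/3$. Theorem \ref{global} gives Plancherel-Rotach asymptotics, with error $\bigO(n^{-1/3})$ away from $0$ and $\pm1$. By Theorem \ref{local} and Lemma \ref{outside}(i), for each fixed $j$,
\begin{equation}
x_{j,n}=(b_an)^{1/a}\bigg(1+u_j\Big(\frac{3}{2\sqrt2\,a\,n}\Big)^{2/3}+o(n^{-2/3})\bigg).
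\end{equation}
The numbers $u_j$ depend only on $p$. By Theorem \ref{combthm}, they are the points of $\R$ which the conformal map onto $\CC\setminus\bigcup_{k\ge0}(T+i\pi k)$ sends to the ends of the channels between consecutive teeth.

\subsection{A closing gap}
Let $V=2x^4-2x^2$ and $\omega=1$ on $\R$. Then $\rho=\frac8\pi x^2\sqrt{1-x^2}$. The origin is an interior point with $\kappa=3$, $c_*^3=\frac83$ and $\tau_n=\pi n/2$. Theorem \ref{local} shows that
\begin{equation}
(-1)^{\lfloor n/2\rfloor}\frac{(\pi m_p)^{1/p}}{E_n}\big(P_ne^{-nV}\big)\Big(\Big(\frac3{8n}\Big)^{1/3}u\Big)
\end{equation}
converges along even $n$ and along odd $n$. The limits are the model functions with $\tau=0$ and $\tau=\pi/2$. For $p=2$ these are the functions associated with the Hastings-McLeod solution of Painlev\'e II at the critical point \cite{BI}. For other $p$ they provide its $L^p$ counterparts.

\end{document}
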